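\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\oB}{\overline{B}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
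\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{A converse theorem for integral sections over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background on sections over curves}
Graber, Harris and Starr \cite{GHS} proved that a proper family of rationally connected varieties over a complex curve has a section. With Mazur they proved a converse \cite{GHMS}. If a proper morphism $X\to B$ has a section over a very general curve of large degree in $B$, then $X$ contains a \emph{pseudo-section}, that is, a subvariety dominating $B$ with rationally connected general fiber. Thus rational connectedness is the only reason for a proper family to have sections over all curves.

For a family which is not proper, sections over an affine curve are integral points over its function field, and the same two questions arise. The existence of integral points has been studied by Hassett and Tschinkel \cite{HT} and by Q.~Chen and Zhu \cite{CZ}, with rational curves replaced by curves meeting the boundary at most once, as in \cite{KM}. Campana \cite{Cam} extended rational connectedness to open varieties, under the name of \emph{slope rational connectedness}, by a vanishing condition on logarithmic tensors. For proper varieties this is the usual notion. For surfaces it is equivalent to $\A^1$-connectedness, by a theorem of Zhu \cite{Zhu}. In any positive dimension it implies that the variety is dominated by images of $\A^1$, by recent work of J.-C.~Chen and Tseng \cite{CT}.

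To our knowledge, the converse problem for integral sections has remained open. The restriction theorems of Fakhruddin \cite{Fak}, Graber and Starr \cite{GS}, and Qu \cite{Qu} concern abelian schemes and closely related families. The proof in \cite{GHMS} does not extend to open varieties. It specializes the curve to a reducible one, and a limit of integral sections may lie entirely in the boundary. It also uses the existence theorem of \cite{GHS}.

\subsection{The approach and the main results}
We prove the converse theorem for arbitrary separated morphisms of finite type, in a quantitative form. Slope rational connectedness is recalled in Definition \ref{defn:src}. An open subset is called \emph{big} if its complement has codimension at least two.

\begin{defn}\label{defn:pseudo}
Let $B$ be a smooth variety, and $\pi:U\to B$ a separated morphism of finite type. A \emph{log pseudo-section} of $\pi$ is a closed subvariety $Z\subset U$ dominating $B$ such that
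\begin{enumerate}
\item the geometric generic fiber of $Z\to B$ is a slope rationally connected variety;
\item for some resolution $Z'\to Z$, the morphism $Z'\to B$ has sections \'etale locally over a big open subset of $B$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:Main}
Given integers $N,\delta,r$ and a real number $0<\epsilon<1$, there is an integer $d_0$ with the following property. Let $\oB\subset\PP^N$ be a smooth projective variety of dimension $m\geq 2$ and degree $\delta$, and $B\subset\oB$ a dense open subset. Let $\pi:U\to B$ be a separated morphism of finite type whose generic fiber has dimension at most $r$. Let $C\subset\oB$ be a very general complete intersection curve of degrees $d_1,\dots,d_{m-1}\geq d_0$, and let $\Sigma\subset C$ be any finite set with
\[|\Sigma|\leq(1-\epsilon)\,d_1\cdots d_{m-1}.\]
Then every section $\sigma:(C\cap B)\setminus\Sigma\to U$ of $\pi$ factors through a log pseudo-section.
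\end{thm}

The bound $d_0$ depends neither on $B$ nor on $\pi$, and $\Sigma$ may be chosen after $C$. The case $|\Sigma|\leq1$ gives the logarithmic form of the theorem of \cite{GHMS}.

\begin{cor}\label{cor:Converse}
Let $B$ be a smooth quasi-projective variety of dimension at least two, and $\pi:U\to B$ a separated morphism of finite type. Suppose that over every smooth closed curve in $B$ there is a section of $\pi$ defined away from at most one point. Then $\pi$ has a log pseudo-section.
\end{cor}

\begin{rem}
The bound on $|\Sigma|$ is asymptotically sharp. Let $U\to\PP^m$ be the complement of the zero section in $\sO(1)$. A log pseudo-section would trivialize $\sO(1)$ over a big open subset, so there is none. A general linear form gives a section over the complement of $d_1\cdots d_{m-1}$ points of $C$.
\end{rem}

\begin{rem}
The restriction of a log pseudo-section to a general curve has a slope rationally connected generic fiber and local integral points everywhere. Strong approximation away from one place, in the sense of \cite{CZ}, would therefore produce a section with at most one pole. Theorem \ref{thm:Main} is the converse of this existence statement. We do not prove the existence statement itself. Nor do we prove Campana's conjecture \cite{Cam} that slope rational connectedness is equivalent to $\A^1$-connectedness in all dimensions.
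\end{rem}

When the fibers contain no affine lines, we obtain a Lefschetz theorem for integral points.

\begin{thm}\label{thm:Lefschetz}
In the situation of Theorem \ref{thm:Main}, assume that every morphism from $\A^1$ to the geometric generic fiber of $\pi$ is constant. Then $\sigma$ is generically the restriction to $C$ of a section of $\pi$ over a big open subset of $B$.
\end{thm}

This covers torsors under semiabelian schemes, and maps to hyperbolic open varieties. In this generality it uses \cite{CT}, which is needed nowhere else. For torsors under semiabelian schemes one can use Lemma \ref{lem:src}(2) instead.

Our second application concerns bad reduction. Landesman and Litt \cite{LL} showed that a very general pointed curve of large genus carries no non-isotrivial abelian scheme of small dimension. In the next statement the curve is special in moduli, and the punctures are arbitrary.

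\begin{thm}\label{thm:Abelian}
Fix $m\geq2$, $g\geq1$ and $0<\epsilon<1$. Let $C\subset\PP^m$ be a very general complete intersection curve of sufficiently large degrees. Then every non-isotrivial principally polarized abelian variety of dimension $g$ over $\C(C)$ has bad reduction at more than $(1-\epsilon)\deg C$ points.
\end{thm}

The order of growth is correct: the pull-back of the Legendre family under a linear projection has at most $3\deg C$ bad fibers.

The proof of Theorem \ref{thm:Main} does not degenerate the curve. The section $\sigma$ deforms with $C$, and its deformations form a family of log maps to a compactification $(X,D)$ of the variety which they sweep out. Inside the relative log tangent sheaf of $(X,D)$ we take the part which is positive on these curves. By the work of Campana and P\u{a}un \cite{CP} and Campana \cite{Cam}, it is a foliation with slope rationally connected leaves. The problem is to show that the image of $\sigma$ in the space of leaves extends to a rational section over $B$.

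As in the method of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}, the derivative of the family is a map from a kernel bundle on $C$. In our case its target has degree at most $|\Sigma|$. The main new step, Theorem \ref{thm:Rigid}, shows that the kernel of such a map is cut out by one linear subspace, independent of the point of $C$. It follows that the leaf through one value of $\sigma$ determines the leaves through all the others, up to a finite ambiguity. A Bertini theorem removes this ambiguity.

\subsection{Outline of the paper}
Section \ref{sec:Kernel} treats quotients of the kernel bundle. Section \ref{sec:Bertini} shows that a very general curve still behaves generically after a bounded number of parameters are adjoined to the ground field. These two sections are independent of $\pi$. In Section \ref{sec:Construction} we construct the log pseudo-section and prove Theorem \ref{thm:Main}. Theorems \ref{thm:Lefschetz} and \ref{thm:Abelian} are deduced in Section \ref{sec:Applications}. The appendix collects the facts on slope rational connectedness that we use.

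\subsection{Conventions}\label{ss:Conventions}
Varieties are integral and separated, and are defined over $\C$ unless another field is named. If $k\subset\C$ is an algebraically closed subfield, a complex point of a $k$-variety is \emph{$k$-generic} if it lies in no proper $k$-closed subset. A set of complex points is \emph{$k$-dense} if it is contained in no such subset.

We write $S=\bigoplus S_j$ for the homogeneous coordinate ring of $\PP^N$, and put
\[n=m-1,\qquad \Pi=d_1\cdots d_n,\qquad V=S_{d_1}\oplus\cdots\oplus S_{d_n}.\]
We fix a countable algebraically closed field $k\subset\C$ over which $\oB$, $B$ and $\pi$ are defined. The curve $C$ is cut out on $\oB$ by a $k$-generic point $f=(f_1,\dots,f_n)\in V$. This is the meaning of \emph{very general}. The curve is smooth and irreducible of degree $\delta\Pi$, and its normal bundle in $\oB$ is $\sN=\bigoplus\sO_C(d_i)$.

The words \emph{for large degrees} mean that all $d_i$ exceed a bound which depends only on $N$, $\delta$ and the numerical constants in the statement.

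\section{Quotients of the kernel bundle}\label{sec:Kernel}

\subsection{Statement of the rigidity theorem}
In this section we fix a surjection $V'\to V$ of finite-dimensional vector spaces. Define a vector bundle $\sM$ on $C$ by the evaluation sequence
\begin{equation}\label{equ:Kernel}
0\to\sM\to V'\otimes\sO_C\to\sN\to0.
\end{equation}
Its fiber $\sM_b$ at $b\in C$ is a subspace of $V'$.

\begin{thm}\label{thm:Rigid}
Fix $r$ and $0<\epsilon<1$. For large degrees the following holds. Let $Q$ be a vector bundle on $C$ with $\rk Q\leq r$ and $\deg Q\leq(1-\epsilon)\Pi$, and let $\phi:\sM\to Q$ be generically surjective. Then there is a subspace $K\subset V'$ such that
\[\ker\phi_b=K\cap\sM_b\]
for all but finitely many $b\in C$.
\end{thm}

The proof is completed in Section \ref{ss:PfRigid}. We will extend $\phi$ to $V'\otimes\sO_C$ at the cost of boundedly many poles, and then compare the degree of the image with the gonality of $C$.

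\subsection{Linear series of small degree}
The first lemma is the vector bundle argument of Reider and Lazarsfeld, see \cite[\S4]{LazLect}. We include it for the constants.

\begin{lem}\label{lem:Extend}
Let $F\subset\PP^N$ be a smooth surface with hyperplane class $H$, and $\Gamma\in|dH|$ a smooth curve. Let $a\geq1$ and $d>4a$. Then every rational function $\psi$ on $\Gamma$ of degree $e\leq a\deg\Gamma$ is the restriction of a rational function on $F$ whose polar divisor has degree at most $(1+4a/d)\,e/d$.
\end{lem}
\begin{proof}
We may assume that $\psi=s_1/s_0$ is nonconstant, where $s_0,s_1$ generate a line bundle $A$ of degree $e$. The kernel $E$ of $(s_0,s_1):\sO_F^2\to A$ is locally free, with $c_1=-\Gamma$ and $c_2=e$. Since $\Gamma^2=d\deg\Gamma>4e$, Bogomolov's instability theorem gives an exact sequence
\[0\to\sO_F(-G)\to E\to I_\xi(G-\Gamma)\to0,\]
where $\xi$ is finite and $(\Gamma-2G)\cdot H>0$.

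The inclusion $\sO_F(-G)\to\sO_F^2$ is a nonzero pair of sections $u_0,u_1$ of $\sO_F(G)$ with $u_0s_0+u_1s_1=0$ on $\Gamma$. Put $y=G\cdot\Gamma$. Then $0\leq y<\Gamma^2/2$, so no nonzero section of $\sO_F(G)$ vanishes on $\Gamma$. Hence $\psi$ is the restriction of $-u_0/u_1$.

Computing $c_2(E)$ gives $y-G^2\leq e$, and the Hodge index theorem gives $G^2\leq y^2/\Gamma^2\leq y/2$. Thus $y\leq2e$, and then
\[y\leq e+4e^2/\Gamma^2\leq(1+4a/d)e.\]
The polar divisor has degree at most $G\cdot H=y/d$.
\end{proof}

\begin{lem}\label{lem:Series}
\begin{enumerate}
\item If all $d_i>4$, then $\gon(C)\geq\prod_i d_i(1+4/d_i)^{-1}$.
\item For each integer $a\geq1$ there is a constant $\kappa(n,\delta,a)$ such that, for large degrees, every line bundle $A$ on $C$ with $\deg A\leq a\deg C$ has $h^0(A)\leq\kappa(n,\delta,a)$.
\end{enumerate}
\end{lem}

Stronger forms of (1) are known, see \cite{LazLect,CCZ}.

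\begin{proof}
We use only that each partial intersection $\oB\cap\{f_1=\dots=f_i=0\}$ is smooth of codimension $i$. This property passes to a general hyperplane section, so we may use induction on $n$. For $n=0$ we have $C=\oB$, and both statements hold with $\kappa(0,\delta,a)=a\delta+1$. For $n>0$ let $F$ be the surface cut out by $f_1,\dots,f_{n-1}$, and let $C'$ be a general hyperplane section of $F$. The inductive hypothesis applies to $C'$.

For (1), apply Lemma \ref{lem:Extend} with $a=1$ to a function of degree $\gon(C)\leq\deg C$. Its extension is nonconstant on $C'$. Hence $\gon(C')\leq(1+4/d_n)\gon(C)/d_n$.

For (2), we may assume $A=\sO_C(R)$ with $R$ effective, and view $H^0(A)$ as a space of rational functions. By Lemma \ref{lem:Extend}, each of them extends to $F$ with polar divisor of degree at most $2a\deg F$. Assume $d_n>6a$. A nonzero linear combination of three such extensions has a zero divisor of degree at most $6a\deg F<\deg C$, so it does not vanish on $C$. Therefore the extensions are unique, and they form a vector space isomorphic to $H^0(A)$.

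Let $G$ be the polar divisor of a general member of this space. The space lies in $H^0(F,\sO_F(G))$, and $G\cdot H\leq2a\deg F$. Since $G-jH$ has negative degree for $j>2a$, we obtain
\[h^0(A)\leq\sum_{j=0}^{2a}h^0\big(C',\sO_{C'}(G-jH)\big)\leq(2a+1)\,\kappa(n-1,\delta,2a).\qedhere\]
\end{proof}

\subsection{A multiplication lemma}
The next lemma plays the role of the multiplication theorem in Green's proof of the Noether--Lefschetz theorem \cite{Green}. Let $Q$ be as in Theorem \ref{thm:Rigid}. Put $E=\omega_C\otimes Q^\vee$, and let $E'\subset E$ be the subsheaf generated by $H^0(E)$.

\begin{lem}\label{lem:Mult}
There is a constant $\lambda=\lambda(N,\delta,r)$ such that, for large degrees, $E/E'$ has finite length at most $\lambda$, and the maps
\[S_{d_i}\otimes H^0(E)\to H^0(E'(d_i))\]
are surjective.
\end{lem}
\begin{proof}
\textbf{Step 1: The cohomology of twists of $Q$.}
Let $M_d$ be the kernel of $S_d\otimes\sO\to\sO(d)$ on $\PP^N$. It is a quotient of $S_{d-1}\otimes M_1$, and $M_1(1)=\Omega^1_{\PP^N}(2)$ is globally generated. The bundle $\sM$ is the direct sum of the $M_{d_i}|_C$ and a trivial bundle. Hence $Q(1)$ is generically generated by its sections.

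By repeatedly saturating a nonzero section, we filter $Q(1)$ with quotients which are line bundles of nonnegative degree. These degrees add up to $\deg Q(1)\leq(r+1)\deg C$. Put $\rho=r+2$. The filtration and Lemma \ref{lem:Series}(2) give
\begin{equation}\label{equ:Bounds}
H^0(Q(1-\rho))=0,\qquad h^0(Q(\rho))\leq\kappa':=r\cdot\kappa(n,\delta,2r+2).
\end{equation}

\textbf{Step 2: A module with a bounded presentation.}
By (\ref{equ:Bounds}) and Serre duality, $H^1(E(\rho-1))=0$. So $E$ is $\rho$-regular as a sheaf on $\PP^N$. Consequently the $S$-module $\bigoplus_{j\geq\rho}H^0(E(j))$ is generated in degree $\rho$, with linear relations. The module
\[R=\bigoplus_{j\geq\rho}H^0(E(j))\big/S_j\cdot H^0(E)\]
is its quotient by a submodule generated in degree $\rho$. Hence $R$ is generated by $R_\rho$, again with linear relations. Its associated sheaf is $E/E'$.

Two forms of degree $\rho$ with no common zero on $C$ give an exact sequence
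\[0\to E(-\rho)\to E^{\oplus2}\to E(\rho)\to0.\]
It shows that $\dim R_\rho\leq h^1(E(-\rho))=h^0(Q(\rho))\leq\kappa'$. Thus $R(\rho)$ is the cokernel of a matrix of linear forms with at most $\kappa'$ rows and $(N+1)\kappa'$ columns.

\textbf{Step 3: Conclusion.}
Such matrices are parametrized by a scheme of finite type which does not depend on the $d_i$. By generic freeness and noetherian induction, their cokernels have finitely many Hilbert polynomials and bounded regularity.

If $E/E'$ had positive rank on $C$, the leading coefficient of its Hilbert polynomial would be at least $\deg C$. This is impossible for large degrees. So $E/E'$ has finite, and hence bounded, length. Once $d_i$ exceeds the regularity of $R$, the map $R_{d_i}\to H^0((E/E')(d_i))$ is injective. This says that $S_{d_i}\cdot H^0(E)=H^0(E'(d_i))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Rigid}}\label{ss:PfRigid}
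Put $Q'=\omega_C\otimes(E')^\vee$. By Lemma \ref{lem:Mult}, it contains $Q$ with colength at most $\lambda$. Let $\eta\in\Ext^1(\sN,Q)$ be the push-out of (\ref{equ:Kernel}) by $\phi$. Its pull-back to $\Ext^1(V'\otimes\sO_C,Q)$ is zero. By Serre duality, $\eta$ is therefore a linear form on $H^0(\sN\otimes E)$ which vanishes on the image of $V'\otimes H^0(E)$. By Lemma \ref{lem:Mult}, this image is $H^0(\sN\otimes E')$. Hence $\eta$ maps to zero in
\[\Ext^1(\sN,Q')=H^0(\sN\otimes E')^\vee,\]
and $\phi$ extends to a map $\Phi:V'\otimes\sO_C\to Q'$.

The image $Q''$ of $\Phi$ is globally generated and has the same rank as $Q'$. For large degrees, Lemma \ref{lem:Series}(1) gives
\[\deg Q''\leq(1-\epsilon)\Pi+\lambda<\gon(C).\]
So the globally generated line bundle $\det Q''$ is trivial, and then $Q''$ is trivial. The surjection $V'\otimes\sO_C\to Q''$ is thus given by a constant linear map. Let $K$ be its kernel. At each point $b$ where both $Q$ and $Q''$ coincide with $Q'$, we have $\ker\phi_b=K\cap\sM_b$. \qed

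\section{A Bertini theorem over larger fields of constants}\label{sec:Bertini}

\subsection{Statement of the Bertini theorem}
The log pseudo-section will depend on $C$, so we cannot assume that $C$ is general with respect to it. It will, however, be defined over an extension of $k$ of bounded transcendence degree. In this section we show that this is enough.

\begin{prop}\label{prop:Bertini}
Fix an integer $c\geq0$. For large degrees, the following hold for every algebraically closed field $k\subset k_1\subset\C$ of transcendence degree at most $c$ over $k$.
\begin{enumerate}
\item The curve $C$ is $k_1$-dense in $\oB$.
\item A generically finite surjective morphism $W_1\to\oB$ of projective $k_1$-varieties which has a section over $C$ is birational.
\item For every prime divisor $\Theta\subset\oB$ defined over $k_1$, there are at least $\Pi-2c$ points at which $C$ meets $\Theta$ transversally and which are $k_1$-generic in $\Theta$.
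\end{enumerate}
\end{prop}

The three statements are proved in the next three subsections.

\subsection{Spreading out the curve}

\begin{constr}\label{cons:Spread}
Let $\sC_V\subset V\times\oB$ be the universal complete intersection. It is a vector bundle over $\oB$. Let $k\subset k'\subset\C$ be algebraically closed. A \emph{spread of $C$ over $k'$} consists of a smooth $k'$-variety $T$, a $k'$-generic point $t\in T(\C)$, and a $k'$-morphism $T\to V$ sending $t$ to $f$, such that $\sC=T\times_V\sC_V$ is smooth over $T$ with connected fibers. We identify $C$ with the fiber over $t$, and write $q:\sC\to\oB$ for the projection.

Any finite collection of points of $C$, and of maps from open subsets of $C$ to $k'$-schemes of finite type, is defined over a finitely generated extension of $k'(f)$. It therefore extends over a suitable spread. We will use two facts.
\begin{enumerate}
\item[(a)] The curve $C$ avoids every $k'$-closed subset of $\sC$ of codimension at least two. It meets a prime $k'$-divisor of $\sC$ only transversally, and at $k'$-generic points of that divisor. Indeed, a $k'$-subvariety which meets $C$ dominates $T$, and a divisor which dominates $T$ is \'etale over $t$.
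\item[(b)] The image of $T_tT\to V$ has dimension equal to the transcendence degree of $k'(f)$ over $k'$. The map $T_tT\otimes\sO_C\to\sN$ induced by $q$ on normal bundles is, up to sign, the evaluation map.
\end{enumerate}
\end{constr}

For the rest of this section we use spreads over $k_1$. The image $V_1$ of $T_tT\to V$ is the tangent space at $f$ to the $k_1$-closure of $f$, and has codimension at most $c$. Let $\sN_1\subset\sN$ be the subsheaf generated by $V_1$.

\begin{lem}\label{lem:Colength}
If all $d_i\geq c$, then $\sN/\sN_1$ has finite length at most $c$.
\end{lem}
\begin{proof}
Otherwise $\sN/\sN_1$ has a quotient $R$ of length $c+1$. It is a quotient of $\sN|_\xi$ for a subscheme $\xi\subset C$ of length at most $c+1$. Such a subscheme imposes independent conditions on forms of degree at least $c$. So $V\to H^0(R)$ is surjective. It kills $V_1$, which has codimension at most $c$, a contradiction.
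\end{proof}

In particular $dq$ is surjective at a general point of $C$, so $q$ is dominant. Since $C$ is $k_1$-dense in $\sC$, this proves Proposition \ref{prop:Bertini}(1).

Let $z_p$ be the length of $\sN/\sN_1$ at $p$, and put $\Delta=\sum z_p\,p$. Then
\begin{equation}\label{equ:Delta}
\sN(-\Delta)\subset\sN_1,\qquad\deg\Delta\leq c.
\end{equation}

\subsection{Generically finite covers}
We prove Proposition \ref{prop:Bertini}(2) by counting sections along a curve with positive normal bundle. The idea goes back to Hartshorne \cite{Har}; compare also Nori's degree bound \cite{Nori}.

By (1) the section lifts to a resolution of $W_1$ over $k_1$, so we may assume that $W_1$ is smooth. Let $\Gamma\cong C$ be the image of the section, and $\sN_\Gamma$ its normal bundle. Spreading out the section factors the evaluation map as
\[T_tT\otimes\sO_C\to\sN_\Gamma\to\sN.\]
The last two bundles have the same rank. So the second map is injective, and its image contains $\sN(-\Delta)$. Dually, $\sN_\Gamma^\vee\subset\bigoplus\sO_C(-d_i)(\Delta)$.

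Let $\nu$ be the degree of $W_1\to\oB$, and $L$ the pull-back of $\sO(1)$. Then
\[h^0(W_1,L^j)=\nu\delta\,\frac{j^m}{m!}+o(j^m).\]
On the other hand, filtering by the order of vanishing along $\Gamma$ gives
\begin{align*}
h^0(W_1,L^j)&\leq\sum_{l\geq0}h^0\big(C,(\Sym^l\sN_\Gamma^\vee)(j)\big)\\
&\leq\sum_{a\in\Z_{\geq0}^n}\max\Big\{0,\ 1+\delta\Pi\Big(j-\sum_ia_i(d_i-c)\Big)\Big\}\\
&=\frac{\delta\Pi}{\prod_i(d_i-c)}\cdot\frac{j^m}{m!}+o(j^m).
\end{align*}
Hence $\nu\leq\prod_i(1-c/d_i)^{-1}$, which is less than $2$ for large degrees. \qed

\subsection{Intersections with divisors}
We prove Proposition \ref{prop:Bertini}(3). By (1), the curve $C$ is not contained in $\Theta$. Let $p\in C\cap\Theta$. By Construction \ref{cons:Spread}(a), the point $(t,p)$ is $k_1$-generic on a component $\Xi$ of $q^{-1}(\Theta)$, and a local equation $x$ of $\Xi$ restricts to a uniformizer of $C$ at $p$.

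Suppose first that $z_p=0$. Then $q$ is smooth at $(t,p)$. So $\Xi$ dominates $\Theta$ and has multiplicity one in $q^*\Theta$. Thus $p$ is $k_1$-generic in $\Theta$, and the intersection at $p$ is transverse.

For any $p\in C\cap\Theta$ we claim that
\begin{equation}\label{equ:Local}
(C\cdot\Theta)_p\leq(1+z_p)\deg\Theta.
\end{equation}
Let $\psi\neq0$ be a function and $\partial$ a vector field on $\oB$, both defined over $k_1$ and regular at $p$. Near $(t,p)$ the function $q^*\psi$ is a unit times $x^e$, where $e=\ord_p(\psi|_C)$. By (\ref{equ:Delta}), the section $x^{z_p}\partial|_C$ is the image under $dq$ of a local section of $T_{\sC}|_C$. Differentiating $q^*\psi$ along that section gives
\[\ord_p\big((\partial\psi)|_C\big)\geq\ord_p(\psi|_C)-1-z_p.\]
Let $\mu\leq\deg\Theta$ be the multiplicity of $\Theta$ at $p$. In \'etale coordinates defined over $k_1$, some derivative of order $\mu$ of a local equation of $\Theta$ is nonzero at $p$. Applying the last inequality $\mu$ times proves (\ref{equ:Local}).

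We have $C\cdot\Theta=\Pi\deg\Theta$. By (\ref{equ:Local}), the points with $z_p>0$ contribute at most $2c\deg\Theta$. Each of the other points contributes $1$. For $\Pi\geq2c$ there are therefore at least $\Pi-2c$ of them. \qed

\section{Construction of the log pseudo-section}\label{sec:Construction}

\subsection{A precise form of the main theorem}
This section proves the following statement, which contains Theorem \ref{thm:Main}. The additional assertion ensures that $C$ does not lie in a locus of special fibers of $Z\to B$.

\begin{thm}\label{thm:Precise}
In the situation of Theorem \ref{thm:Main}, there is an algebraically closed field $k\subset k_1\subset\C$, of transcendence degree at most $m+r$ over $k$, such that $C$ is $k_1$-dense in $\oB$ and $\sigma$ factors through a log pseudo-section defined over $k_1$.
\end{thm}

We take the degrees so large that Theorem \ref{thm:Rigid} holds, Proposition \ref{prop:Bertini} holds with $c=m+r$, and $\epsilon\Pi>2c$.

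\subsection{The family of log maps}
Choose a spread of $C$ over $k$ on which $\Sigma$ extends to a disjoint union of sections $\Sigma_T$, and $\sigma$ extends to a $B$-morphism
\[\sigma_T:q^{-1}(B)\setminus\Sigma_T\to U.\]
Since $f$ is $k$-generic, we may assume that $T\to V$ is smooth. Then $q:\sC\to\oB$ is smooth. Its relative tangent bundle restricts on $C$ to the bundle $\sM$ of (\ref{equ:Kernel}), with $V'=T_tT$.

Let $Z_0\subset U$ be the closure of the image of $\sigma_T$. It is a $k$-variety which dominates $B$, so $\dim Z_0\leq m+r$. Take a log model $(X,D)$ of $Z_0$ over $k$, as in Definition \ref{defn:src}, on which the map to $\oB$ is a morphism $h:X\to\oB$. Then $\sigma_T$ lifts to a dominant rational map $u:\sC\dashrightarrow X$. By Construction \ref{cons:Spread}(a), it is regular along $C$.

\begin{lem}\label{lem:Model}
The log model can be chosen so that $u(C)$ avoids every $k$-closed subset of $X$ of codimension at least two.
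\end{lem}
\begin{proof}
Since $u$ is generically flat, only finitely many prime divisors of $\sC$ are mapped into subsets of codimension at least two. The valuation of each of them restricts on $k(X)$ to a multiple of a divisorial valuation \cite[Lemma 4.1]{BHJ}. Pass to a higher log model on which these valuations are given by divisors. Now every prime divisor of $\sC$ has an image of codimension at most one. The lemma follows from Construction \ref{cons:Spread}(a).
\end{proof}

Let $\sM^-\subset\sM$ be the subsheaf of sections whose value at each point of $\Sigma$ is tangent to $\Sigma_T$. Its colength is at most $|\Sigma|$.

\begin{lem}\label{lem:LogDer}
The derivative of $u$ maps $\sM^-$ into $u^*T_X(-\log D)|_C$.
\end{lem}
\begin{proof}
Let $p\in C$ with $u(p)\in D$. Near $p$, the set $u^{-1}(D)$ is a smooth divisor $\{x=0\}$ transverse to $C$. The pull-back of a logarithmic $1$-form is a combination of $dx/x$ and regular forms. It is therefore enough to show that $dx(v)$ vanishes at $p$ for every local section $v$ of $\sM^-$.

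Since $X\setminus D\to Z_0$ is proper, $u^{-1}(D)$ is contained in $\Sigma_T\cup q^{-1}(\oB\setminus B)$. If $\{x=0\}$ lies in $\Sigma_T$, the vanishing is the definition of $\sM^-$. Otherwise it is a component of $q^{-1}(\Theta)$ for a prime divisor $\Theta\subset\oB\setminus B$. As $q$ is smooth, we may then take for $x$ the pull-back of a local equation of $\Theta$, and $dx$ vanishes on all of $\sM$.
\end{proof}

Note that the contact orders with $D$ play no role, and that the points of $C\setminus B$ impose no condition. This is why $d_0$ is independent of $B$ and $\sigma$.

\subsection{The positive foliation}
The class $\alpha=u_*[C]$ is movable, because $u$ is dominant and $t$ is $k$-generic. It is also the class of a fiber over a $k$-point of $T$. Consider the saturated subsheaf
\[\sT=\ker\big(T_X(-\log D)\to h^*T_{\oB}\big),\]
which is closed under the Lie bracket. Let $\sP\subset\sT$ be the part of positive slope in the Harder--Narasimhan filtration for $\alpha$, and put $\sQ=\sT/\sP$. Either sheaf may be zero. Both are defined over $k$, by the uniqueness of the filtration. The sheaf $\sQ$ is torsion free, and $c_1(\sQ)\cdot\alpha\leq0$.

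The bracket induces an $\sO_X$-linear map $\sP\otimes\sP\to\sQ$. It vanishes, since all slopes of the source are positive by Section \ref{ss:Foliations}, and no slope of the target is positive. Thus Theorem \ref{thm:Campana} applies to $\sP$.

The functions in $k(X)$ killed by $\sP$ form a subfield which is algebraically closed in $k(X)$ and contains $k(\oB)$. Its transcendence degree is $\dim X-\rk\sP$. Indeed, Theorem \ref{thm:Campana} provides that many complex first integrals with independent differentials, and these can be specialized to $k$. Let $W$ be a smooth projective model of this field with a morphism to $\oB$. We obtain dominant rational maps over $k$,
\[\gamma:X\dashrightarrow W,\qquad w=\gamma\circ u:\sC\dashrightarrow W,\]
with $\sP=\ker d\gamma$ generically and $\dim W\leq m+r$.

\begin{prop}\label{prop:Constant}
There is a subspace $K\subset T_tT$ such that, for all but finitely many $b\in C$, the kernel of $dw$ at $(t,b)$ is $K\cap\sM_b$.
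\end{prop}
\begin{proof}
The torsion-free sheaves $T_X(-\log D)/\sT$ and $\sQ$ are locally free along $u(C)$, by Lemma \ref{lem:Model}. Hence $u^*\sT|_C$ is a subbundle of $u^*T_X(-\log D)|_C$, and $Q_0=u^*\sQ|_C$ is a vector bundle of rank at most $r$ and of degree $c_1(\sQ)\cdot\alpha\leq0$.

Since $h\circ u=q$, the map of Lemma \ref{lem:LogDer} lands in $u^*\sT|_C$ generically, and therefore everywhere. We obtain a map $\phi:\sM^-\to Q_0$. It is generically surjective, because $u$ is smooth at a general point of $C$. At such a point $b$, the kernel of $dw$ is $\ker\phi_b$.

Let $Q=Q_0+\phi(\sM)$, where the sum is taken in the sheaf of rational sections of $Q_0$. Then $Q/Q_0$ is a quotient of $\sM/\sM^-$, so
\[\deg Q\leq|\Sigma|\leq(1-\epsilon)\Pi.\]
Now apply Theorem \ref{thm:Rigid} to $\phi:\sM\to Q$.
\end{proof}

\subsection{A rational section of the space of leaves}
Choose $b_1,b_2\in C$ outside the finite set of Proposition \ref{prop:Constant}, such that $(t,b_1,b_2)$ is a $k$-generic point of $\sC\times_T\sC$. This is possible because $k$ is countable. Put $w_i=w(t,b_i)$, and let $k_1$ be the algebraic closure of $k(w_1)$ in $\C$. Its transcendence degree over $k$ is $\dim W\leq m+r$, so Proposition \ref{prop:Bertini} applies to it. Let $W_1\subset W$ be the $k_1$-closure of $w_2$.

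\begin{prop}\label{prop:Section}
The variety $W_1$ contains $w(C)$, and $W_1\to\oB$ is birational.
\end{prop}
\begin{proof}
Write a tangent vector to $\sC\times_T\sC$ at $(t,b_1,b_2)$ as $(v,\xi_1,\xi_2)$, with $v\in T_tT$ and $\xi_i\in T_{b_i}\oB$. Suppose that it is killed by the derivatives of $w\circ\mathrm{pr}_1$ and $q\circ\mathrm{pr}_2$. The first condition gives $v\in K$, by Proposition \ref{prop:Constant}. The second gives $\xi_2=0$, so $v\in\sM_{b_2}$. By Proposition \ref{prop:Constant} again, the vector is killed by the derivative of $w\circ\mathrm{pr}_2$.

Since the point is $k$-generic and the characteristic is zero, it follows that $w_2$ is algebraic over $k(w_1,b_2)$. Hence $\dim W_1\leq m$.

The curve $C$, the map $w|_C$ and the variety $W_1$ are all defined over the algebraic closure of $k(t,b_1)$. Over that field $b_2$ is a generic point of $C$. As $w_2\in W_1$, we conclude that $w(C)\subset W_1$. By Proposition \ref{prop:Bertini}(1), the map $W_1\to\oB$ is surjective, and so generically finite. It has the section $w|_C$ over $C$. It is birational by Proposition \ref{prop:Bertini}(2).
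\end{proof}

\subsection{Proof of Theorem \ref{thm:Precise}}
Replace $(X,D)$ by a higher log model over $k$ on which $\gamma$ is a morphism. Let $W^\circ\subset W$ be a dense $k$-open subset over which $\gamma$ is smooth with connected fibers, and $D$ has relative simple normal crossings. For a very general fiber $F$, the pair $(F,D|_F)$ is a log model of the closure of a leaf of $\sP$. By Theorem \ref{thm:Campana}, the variety $F\setminus D$ is slope rationally connected. The fibers over $k$-generic points are base changes of the geometric generic fiber, so the latter has the same property.

Let $X_1$ be the closure of $\gamma^{-1}(W_1\cap W^\circ)$. It is a $k_1$-variety, and it contains $u(C)$. Let $Z\subset U$ be the image of $X_1\setminus D$. It is closed, since $X\setminus D\to Z_0$ is proper, and $\sigma$ factors through it.

The point $u(t,b_2)\in X_1$ is $k$-generic in $X$. So it lies over the open subset of $Z_0$ above which $X\setminus D\to Z_0$ is an isomorphism, and $X_1\setminus D\to Z$ is proper and birational. It is a smooth point of $X_1$, because $w_2$ is $k_1$-generic in $W_1$. Thus $\sigma(b_2)$ is a smooth point of $Z$.

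We check the two conditions of Definition \ref{defn:pseudo}. By Proposition \ref{prop:Section}, the generic fiber of $X_1\to\oB$ is the fiber of $\gamma$ over the generic point of $W_1$. That point lies over the generic point of the $k$-variety $W$, since $w_2$ is $k$-generic. So the geometric generic fiber of $Z\to B$ is integral, and has as a log model a base change of the geometric generic fiber of $(X,D)\to W$. This proves (1).

For (2), take a resolution $Z'\to Z$ over $k_1$ which is an isomorphism over the smooth locus. The section $\sigma$ meets that locus, so it lifts to $\sigma':(C\cap B)\setminus\Sigma\to Z'$. Let $\Theta\subset\oB$ be a prime $k_1$-divisor which meets $B$. Since $\Pi-2c>|\Sigma|$, Proposition \ref{prop:Bertini}(3) gives a point $p\in C\setminus\Sigma$ which is $k_1$-generic in $\Theta$, and at which $C$ is transverse to $\Theta$. In particular $p\in B$.

A local equation of $\Theta$ has order one on $C$ at $p$. So its pull-back to $Z'$ has nonzero differential at $\sigma'(p)$. The fiber of $Z'$ over the generic point of $\Theta$ is therefore regular at the image of $\sigma'(p)$, hence smooth there. Also $Z'$ is flat over the discrete valuation ring $\sO_{B,\Theta}$. Thus $Z'\to B$ is smooth at $\sigma'(p)$.

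The image of the smooth locus of $Z'\to B$ is a $k_1$-open subset of $B$. We have shown that it meets every prime $k_1$-divisor of $B$, so it is big. A smooth surjection has sections \'etale locally, and (2) follows. \qed

\section{Extension of sections and bad reduction}\label{sec:Applications}

\subsection{Proof of Theorem \ref{thm:Lefschetz}}
Let $Z$ and $k_1$ be as in Theorem \ref{thm:Precise}. By Lemma \ref{lem:src}(3), the geometric generic fiber of $Z\to B$ is a point. So $Z\to B$ is birational, and its inverse is a rational section $\tau$ defined over $k_1$. Since $C$ is $k_1$-dense, $\tau$ is defined at a general point of $C$ and agrees there with $\sigma$. The \'etale local sections of Definition \ref{defn:pseudo}(2) agree generically with $\tau$. By descent, $\tau$ is regular on a big open subset. \qed

\subsection{Proof of Theorem \ref{thm:Abelian}}
Let $\sA$ be the fine moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure. The group $G=\mathrm{Sp}_{2g}(\Z/3)$ acts on it, and $\sA/G$ is the coarse moduli space without level. On a smooth projective toroidal compactification of $\sA$, the log cotangent bundle is the symmetric square of the extended Hodge bundle \cite[Chapter IV]{FC}, which is nef \cite{Kaw}. By Lemma \ref{lem:src}(2), every morphism from a slope rationally connected variety to $\sA$ is constant.

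Let $Y'\to\sA$ parametrize $(g+1)$-tuples of invariant $1$-forms which span the Hodge bundle. An automorphism of an abelian variety which fixes all invariant forms is trivial. So $G$ acts freely on $Y'$, and the variety $Y=Y'/G$ represents principally polarized abelian schemes with such a tuple.

Suppose that $A$ has at most $(1-\epsilon)\deg C$ points of bad reduction. Let $\Sigma$ consist of these points and one more. Then $C\setminus\Sigma$ is affine, so the Hodge bundle of $A$ over it is generated by $g+1$ sections. This gives a section over $C\setminus\Sigma$ of the projection $\PP^m\times Y\to\PP^m$. Apply Theorem \ref{thm:Precise}, with $\epsilon/2$ in place of $\epsilon$, to obtain $Z$ and $k_1$.

Pull back the cover $Y'\to Y$ to the interior of a log model of the geometric generic fiber of $Z$. By Lemma \ref{lem:src}(1), each connected component is slope rationally connected, and so maps to a point of $\sA$. Hence $Z\to\sA/G$ factors generically through a rational map $j:\PP^m\dashrightarrow\sA/G$ defined over $k_1$. Since $C$ is $k_1$-dense, the moduli map of $A$ is $j|_C$. It remains to show that $j$ is constant.

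The lifts of $j$ to $\sA$ over an algebraic closure of $\C(\PP^m)$ form one $G$-orbit. Let $R$ be the strict henselization of $\PP^m$ at the generic point of a prime divisor. By Definition \ref{defn:pseudo}(2), the map $j$ lifts to $Y(R)$, hence to $Y'(R)$ and to $\sA(R)$. So all its lifts lie in $\sA(R)$. Their field of definition is thus unramified in codimension one. By purity and the simple connectedness of $\PP^m$, it equals $\C(\PP^m)$.

Therefore $j$ lifts to a morphism from a big open subset of $\PP^m$ to $\sA$. This open subset contains the line through two general points, and the morphism is constant on that line. So $j$ is constant, and $A$ is isotrivial. \qed

\appendix

\section{Prerequisites on slope rational connectedness}

\subsection{Definitions}
The ground field here is algebraically closed of characteristic zero. Results quoted over $\C$ carry over by the Lefschetz principle.

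\begin{defn}\label{defn:src}
A \emph{log model} of a variety $Y$ is a smooth projective variety $X$ with a reduced simple normal crossings divisor $D$ and a proper birational morphism $X\setminus D\to Y$. We call $Y$ \emph{slope rationally connected} if, for every line bundle $L$ on $X$,
\[H^0\big(X,\Omega^1_X(\log D)^{\otimes j}\otimes L\big)=0\qquad\text{for }j\gg0.\]
In particular a point is slope rationally connected.
\end{defn}

For the pair $(X,D)$ this is one of the equivalent conditions in \cite[Theorem 1.1]{Cam}. It does not depend on the log model. Indeed, any two log models are dominated by a third, and a morphism $\mu$ of log models identifies the spaces of sections for $L$ and $\mu^*L$. Moreover every line bundle on the source of $\mu$ embeds in some $\mu^*L$. It suffices to test the powers of one ample line bundle, so the condition is invariant under extension of the ground field.

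\subsection{Foliations of positive slope}\label{ss:Foliations}
A curve class $\alpha$ on a smooth projective variety is \emph{movable} if it has nonnegative degree on all effective divisors. Torsion-free sheaves have Harder--Narasimhan filtrations for the slope $\mu_\alpha=c_1\cdot\alpha/\rk$. The minimal slope $\mu_{\alpha,\min}$ is additive under tensor products modulo torsion. For these facts see \cite[\S2]{CP}.

\begin{thm}[{\cite[Theorem 1.1]{CP}, \cite[Theorem 1.6]{Cam}}]\label{thm:Campana}
Let $X$ be a smooth complex projective variety, $D$ a reduced simple normal crossings divisor, and $\alpha$ a movable class. Let $\sP\subset T_X(-\log D)$ be a saturated subsheaf which is closed under the Lie bracket. Assume that $\sP=0$ or $\mu_{\alpha,\min}(\sP)>0$. Then $\sP$ is generically the relative tangent sheaf of a dominant rational map with irreducible general fibers, and the closure in $X\setminus D$ of a very general fiber is slope rationally connected.
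\end{thm}

The algebraicity is proved in \cite{CP}, and the last assertion in \cite{Cam}. There it is stated for the fibers of a birational model $(X',D')$ on which the map is regular, and $D'$ is at least the reduced preimage of $D$. Lowering $D'$ to that preimage only decreases the sheaves of tensors, which gives the form above.

\subsection{Three consequences}

\begin{lem}\label{lem:src}
Let $Y$ be slope rationally connected, with log model $(X,D)$.
\begin{enumerate}
\item Every connected finite \'etale Galois cover of $X\setminus D$ is slope rationally connected.
\item Let $(X_0,D_0)$ be a smooth projective simple normal crossings pair such that $\Omega^1_{X_0}(\log D_0)$ is nef. Then every morphism $Y\to X_0\setminus D_0$ is constant.
\item If $\dim Y>0$, there is a nonconstant morphism $\A^1\to Y$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $\mu:X'\to X$ be the normalization of $X$ in the cover, and $\nu$ its degree. Over the complement of the singular locus of $D$, the variety $X'$ is smooth and its log cotangent bundle is $\mu^*\Omega^1_X(\log D)$. Resolve $X'$ without changing this open subset. It suffices to test line bundles pulled back from $X$. A nonzero section as in Definition \ref{defn:src} then gives a section of $\mu^*(\Omega^1_X(\log D)^{\otimes j}\otimes L)$ over the open subset. The symmetric product of its conjugates descends to a nonzero section of $\Omega^1_X(\log D)^{\otimes j\nu}\otimes L^\nu$ on a big open subset of $X$, hence on $X$. This bounds $j$.

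For (2), Griffiths' vanishing theorem and Castelnuovo--Mumford regularity \cite[\S7.3, \S1.8]{LazPos} give a line bundle $L$ such that $\Sym^j\Omega^1_{X_0}(\log D_0)\otimes L$ is globally generated for all $j$. We may assume that the morphism extends to $X\to X_0$. If it is nonconstant, then for every $j$ one of these sections has nonzero pull-back to $X$. This contradicts Definition \ref{defn:src}.

For (3), suppose that $K_X+D$ is pseudo-effective. Then there is an ample $L$ such that $j(K_X+D)+L$ has a nonzero section for infinitely many $j$ \cite[Chapter V]{Nak}. This is impossible, since $\sO_X(K_X+D)$ is a direct summand of a tensor power of $\Omega^1_X(\log D)$. By \cite{BDPP}, the variety $X$ is therefore covered by curves of negative $(K_X+D)$-degree. By \cite[Theorem 1.1]{CT}, through a general point of any such curve not contained in $D$ there passes a rational curve, not contained in $D$, whose normalization meets $D$ in at most one point. Choose the point where $X\setminus D\to Y$ is an isomorphism.
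\end{proof}

\end{document}
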